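# The strong shock on a wedge is unstable and the weak shock is stable: a nonlinear dichotomy for potential flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Supersonic flow onto a wedge admits two attached shocks, a weak one and a strong one. We separate them by their nonlinear dynamics in unsteady potential flow. Every weak transonic shock is stable on finite time intervals under small smooth perturbations of the downstream flow. Every strong shock is unstable in the same norm, and its initial value problem is ill-posed. We also prove that in three or more dimensions the steady strong shock does not survive small compactly supported perturbations of the wedge. No restriction is placed on the upstream Mach number or the adiabatic exponent.

## 1. Introduction

### 1.1 Previous results

Courant and Friedrichs [11, p. 317] asked which of the two attached shocks occurs. They noted that the strong one is often said to be unstable, but that no convincing proof had been given. To my knowledge, the best previous results are the following.

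* **Steady flow in two dimensions.** Both shocks are structurally stable [7, 9, 10], so this criterion does not separate them.
* **Steady flow in higher dimensions.** Chen and Fang [9] proved stability of the weak transonic shock when the edge is unperturbed, and left the strong shock open. Chen, Chen and Xiang [8] allowed perturbations up to the edge. For the strong shock at large Mach number and small wedge angle, Li, Xu and Yin [17] showed that attachment at one point already determines the flow, so the problem is overdetermined. They did not produce a perturbation for which attachment fails [17, Remark 1.2].
* **Self-similar flow.** The weak shock is the long-time limit of a special self-similar solution [1, 13].
* **General unsteady perturbations.** Blokhin and his collaborators studied the *linearized* Euler equations, for the strong shock and for the weak supersonic shock [2, 3, 4]. Nonlinear results for a shock meeting a wall are available for normal shocks [14]. The survey [6, §6] lists the dynamics of the strong shock as an open problem.

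We prove nonlinear stability and instability theorems for the unsteady problem. We also answer the question left open in [9] in the negative.

### 1.2 Setting

Fix $\gamma>1$. Potential flow is governed by
$$\rho_t+\operatorname{div}(\rho\nabla\Phi)=0,\qquad \Phi_t+\tfrac12|\nabla\Phi|^2+\frac{\rho^{\gamma-1}}{\gamma-1}=\text{const},\tag{1.1}$$
with sound speed $c=\rho^{(\gamma-1)/2}$. Write $\partial=(\partial_t,\nabla)$ and $J(\partial\Phi)=(\rho,\rho\nabla\Phi)$.

The wedge face is $\{x_2=0,\ x_1>0\}$. The background shock is a ray from the tip $x=0$, at angle $\beta\in(0,\pi/2)$ to the face. It separates the supersonic state $\Phi^-=U^-\cdot x$ from the state $\Phi^+=qx_1$, which fills an open sector $\Omega_0$. The densities satisfy $\rho_-<\rho_+$.

We assume $M=q/c_+<1$. This holds for all strong shocks and, by definition, for the weak transonic ones. Put $M_*=\sqrt{1-M^2}$, and define $\theta$ and $\lambda$ by
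$$\tan\theta=M_*\tan\beta,\qquad \tan(\lambda\theta)=\frac{\rho_-}{\rho_+}\cot\theta,\qquad \theta,\ \lambda\theta\in(0,\pi/2).\tag{1.2}$$
**The shock is weak if $\lambda>1$ and strong if $\lambda<1$.** See §2, or [9, Remark 8.2], where $\lambda-1$ is called $\sigma_{\rm s}$.

An *attached flow* on $[0,T]$ consists of a region $\Omega=\{x_2>0,\ x_1>s(t,x_2)\}$ and a solution $\Phi=\Phi^++\varphi$ of (1.1) in $\Omega$. The state ahead of the shock $x_1=s$ is $\Phi^-$. We require:

* $s$ is continuous and $s(t,0)=0$.
* $\varphi$ is $C^2$ in $\Omega$, continuous on $\overline\Omega$, and $C^1$ on $\overline\Omega$ away from the tip.
* $\varphi_{x_2}=0$ on the face.
* On the shock, the Rankine–Hugoniot conditions hold:
$$\Phi=\Phi^-,\qquad G(\partial\Phi):=\big(J(\partial\Phi)-J(\partial\Phi^-)\big)\cdot(\partial\Phi^--\partial\Phi)=0.$$

The initial data are $(\varphi,\varphi_t)=(\varphi_0,\varphi_1)$ on $\Omega_0$. The gradient $\partial\varphi$ measures the perturbation of velocity and density. With $r$ the distance to the tip, we set
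$$\hat r=\frac r{1+r}.$$

### 1.3 Results

**Theorem A (the weak shock is stable).** Let $\lambda>1$, $0<\alpha<\min(\lambda-1,\frac13)$ and $T>0$, and let $\mathcal K\subset\Omega_0$ be compact. There are $N,\delta_0,\varepsilon_0,C>0$ with the following property. For smooth data supported in $\mathcal K$ with $\delta=\|(\varphi_0,\varphi_1)\|_{C^N}\le\delta_0$, there is an attached flow on $[0,T]$ with
$$|\partial\varphi|+\hat r|\partial^2\varphi|\le C\delta\,\hat r^\alpha .$$
It is unique among attached flows with $|\partial\varphi|\le\varepsilon_0\hat r^\alpha$.

**Theorem B (the strong shock is unstable).** Let $\lambda<1$. There is a linear functional $\Lambda$ on $C_c^\infty(\Omega_0)^2$, nontrivial on the data supported in any given disc, with the following property. If $\Lambda(\varphi_0,\varphi_1)\ne0$, there is $T>0$ such that:

1. For each $\alpha\in(0,\frac12)$ there are $\varepsilon_0,\delta_0>0$ such that, for $0<\delta\le\delta_0$, no attached flow on $[0,T]$ with data $\delta(\varphi_0,\varphi_1)$ satisfies
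$$|\partial\varphi|\le\varepsilon_0(\hat r+\delta)^\alpha .$$
2. If $\lambda<\frac12$, the same holds with $\alpha=0$.

So the norm $\sup\hat r^{-\alpha}|\partial\varphi|$, which stays $O(\delta)$ for the weak shock, cannot stay below a fixed $\varepsilon_0$ for the strong shock. This holds however small $\alpha$ is.

The condition $\lambda<\frac12$ is equivalent to $\cos\theta<\rho_+/(\rho_++\rho_-)$. For each upstream state, it holds for the strong shock on all sufficiently thin wedges.

**Theorem C (ill-posedness).** Let $\lambda<1$. There are smooth data, arbitrarily small in any $C^k$ and vanishing to infinite order on $\partial\Omega_0$, for which no attached flow with Hölder continuous $\partial\varphi$ exists in any neighbourhood of $(t,x)=(0,0)$.

For the last theorem, let $x=(x_1,x_2,x')\in\mathbb R^d$ with $d\ge3$, and keep the same background. Steady attached flows are defined as above, with the shock issuing from the edge and with $\varphi$ of class $C^2$ up to the boundary away from the edge.

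**Theorem D (steady instability for $d\ge3$).** Let $\lambda<1$. There is $\varepsilon_0>0$ such that no steady attached flow with $|\nabla\varphi|\le\varepsilon_0$ exists for the following wedge faces.

* (a) $\{x_2=0,\ x_1>e_0(x')\}$, for any nonzero $e_0\in C_c^\infty(\mathbb R^{d-2})$.
* (b) $\{x_2=\delta\psi(x_1)\chi(\delta x')\cos x_3,\ x_1>0\}$, for $0<\delta\le\varepsilon_0$. Here $\psi\in C_c^\infty(0,\infty)$ is a suitable fixed function, and $\chi\in C_c^\infty$ is fixed with $\chi(0)=1$.

No condition is imposed at infinity beyond the gradient bound. The perturbations in (b) belong to the class for which [9] proves stability of the weak shock.

**Scope.** The theorems concern potential flow, and the critical case $\lambda=1$ is not treated. Theorem A is a finite-time statement. For $\frac12\le\lambda<1$, Theorem B gives the unweighted lower bound $\varepsilon_0\delta^\alpha$ for every small $\alpha>0$, rather than a constant. We do not determine how the flow continues once it leaves the attached strong configuration. In particular, there is no conflict with the numerical finding [12] that time-asymptotic stability alone does not exclude the strong shock.

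**Method.** An acoustic wave reaching the tip excites a potential of size $r^\lambda$, whose gradient is unbounded exactly when the shock is strong. The main tool for making this nonlinear is an energy inequality in the sector that needs no bounds on second derivatives of the unknown flow.

We use the partial hodograph transformation as in [9, 18], Morawetz multipliers in the form used in [19], and weighted elliptic theory in the style of [16, 20]. The use of high-order approximate solutions to prove instability follows Grenier [15].

Implicit constants may depend on the background, on fixed exponents and on $T$. They never depend on $\delta$ or $\varepsilon$.

## 2. Reduction to a fixed sector

Let $e=(\cos\beta,\sin\beta)$ and $\nu=(\sin\beta,-\cos\beta)$. The background jump conditions give
$$U^--(q,0)=j\nu,\qquad j=\frac{\rho_+-\rho_-}{\rho_-}\,q\sin\beta,\qquad J^+-J^-=(\rho_+-\rho_-)(1,q\cos\beta\,e).$$

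Put $k=j\sin\beta$. For an attached flow with $|\partial\varphi|$ small, define
$$y=(x_1-\varphi/k,\ x_2),\qquad w(t,y)=\varphi(t,x)/k .$$
Then $\Phi^--\Phi=j\nu\cdot y$, and $y_1$ increases with $x_1$. So each time slice of $\Omega$ is mapped onto $\Omega_0$, and
$$w(t,0)=0,\qquad |y|\approx|x|,\qquad \partial\varphi=\frac{k\,\partial w}{1+w_{y_1}}.$$
Conversely, this transformation can be inverted for any $w$ with small gradient.

Let $\mathsf p=\rho^\gamma/\gamma$, regarded as a function of $\partial\Phi$. Then $J=-\mathsf p'$, so (1.1) is an Euler–Lagrange equation. Changing variables in the action shows that $w$ solves the Euler–Lagrange equation of
$$L(p)=(1+p_1)\,\mathsf p\Big(\partial\Phi^++\frac{kp}{1+p_1}\Big),\qquad p=(p_0,p_1,p_2).$$
This function is even in $p_2$. Its Hessian form at $0$ is
$$k^2\rho_+\big(c_+^{-2}(p_0+qp_1)^2-p_1^2-p_2^2\big).$$

From now on call the physical time $t_*$. Replace $y_1$ by $M_*y_1$, and introduce a new time $t$ by
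$$t=c_+M_*t_*+My_1 .$$
The Hessian form becomes $k^2\rho_+(p_0^2-p_1^2-p_2^2)$. In polar coordinates $(r,\omega)$, the sector becomes $K=\{0<\omega<\theta\}$. The shock is $\Gamma=\{\omega=\theta\}$, with outward normal derivative $u_n=u_\omega/r$. We call $\{\omega=0\}$ the wall.

The linearization of $G$ is
$$j\,\nu\cdot J'\partial\varphi-(\rho_+-\rho_-)(\partial_{t_*}+q\cos\beta\,e\cdot\nabla)\varphi .$$
With $D_\beta=(1-M^2\sin^2\beta)^{1/2}$, in the new variables
$$\nu\cdot J'\partial=-\rho_+D_\beta\,\partial_n,\qquad \partial_{t_*}+q\cos\beta\,e\cdot\nabla=\frac{c_+D_\beta^2}{M_*}(\partial_t+M\cos\theta\,\partial_r).$$
So the linearization is a negative multiple of
$$Bu=u_n+b(u_t+vu_r),\qquad v=M\cos\theta\in(0,1),\qquad b=\frac{\rho_-}{\rho_+M\sin\theta}.$$
By (1.2), $a:=bv=\tan\lambda\theta$.

In particular, $\partial G/\partial q$ has the sign of $-By_1=\sin\theta-a\cos\theta$, which is the sign of $1-\lambda$. The function $G$ is positive inside the shock polar. The ray of velocities parallel to the face enters the polar at the strong state and leaves it at the weak state. This gives the classification stated after (1.2).

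With $P=\partial_t^2-\Delta$, we have arrived at the case $f=0$ of
$$\begin{aligned}
\mathcal P(w)&:=Pw+\partial_i\big[H_{p_i}(\partial w)\big]=f&&\text{in }K,\\
\mathcal B(w)&:=Bw+g(\partial w)=0&&\text{on }\Gamma,\\
w_\omega&=0\ \text{ on the wall},\qquad w(t,0)=0 .
\end{aligned}\tag{2.1}$$
Here $H=O(|p|^3)$ and $g=O(|p|^2)$ are smooth, and $H$ is even in $p_2$. In §§3–6, all unknowns satisfy the wall condition.

**Replacing data by a source.** For small data supported in $\mathcal K$, the ordinary Cauchy problem has a smooth solution $w^0$ for $|t_*|\le t_1$. If $t_1$ is small, $w^0$ is supported in a fixed compact subset of $\{t>0\}\times K$.

Let $\zeta(t_*)$ be smooth, equal to $1$ near $0$, and zero for $t_*\le-t_1/2$. Extend $w$ to $t_*<0$ by $\zeta w^0$. The extension is $C^1$ and piecewise $C^2$, and it vanishes for $t\le0$. It solves (2.1) with
$$f=\mathbf 1_{\{t_*<0\}}\,\mathcal P(\zeta w^0)\in C_c^\infty\big((0,\infty)\times K\big).\tag{2.2}$$

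Each $C^m$ norm of $f$ is bounded by some $C^N$ norm of the data. For data $\delta(\varphi_0,\varphi_1)$ we have, in every $C^m$,
$$f=f_\delta=\delta f_1+O(\delta^2),\qquad f_1=\mathbf 1_{\{t_*<0\}}P(\zeta w^{\rm lin}),\tag{2.3}$$
where $w^{\rm lin}$ solves the linearized Cauchy problem. Fix $R_0\ge1$ so that these sources are supported in $\{t<R_0,\ r<R_0\}$.

## 3. The energy inequality

Put
$$e(u)=|\partial u|^2+u^2/r^2 .$$
The functions considered here either have bounded $e(u)$ and bounded spatial support, or lie in the weighted spaces of §4 with exponent $\sigma>\frac12$. In both cases $e(u)/r$ is integrable near the tip, so the tip contributes no boundary terms.

**Lemma 1.** Let $0<\eta<1$. If $\lambda=\frac12$, fix $R$ and assume $u=0$ for $r\ge R$. There are a quadratic functional $E$ and a multiplier $\mathcal Xu=Xu+Yu$ such that
$$\frac{dE}{dt}+cD(u)\le\int_KPu\,\mathcal Xu+C\int_\Gamma|Bu|\,e(u)^{1/2},\tag{3.1}$$
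where $c>0$ and
$$D(u)=\int_K\frac{\hat r^\eta\,e(u)}{r(1+r)}+\int_\Gamma\hat r^{\eta_0}e(u),\qquad \eta_0=\begin{cases}\eta,&\lambda=\frac12,\\0,&\lambda\ne\frac12.\end{cases}$$
They have the following properties.

* $E\approx\int_Ke(u)$ and $|\mathcal Xu|\lesssim e(u)^{1/2}$, with constants independent of $\eta$ and $R$.
* The vector field $X$ and the function $Y$ are independent of $t$, and $X$ is tangent to the wall.
* $|\nabla X|+|Y|+r|\nabla Y|\lesssim1/r$. If $\lambda<\frac12$, this improves to $\hat r^\eta/r$.

*Proof.* We use the following identity on $(0,\theta)$, valid for $0\le s\theta<\pi/2$:
$$\int_0^\theta(U_\omega^2-s^2U^2)\,d\omega+s\tan(s\theta)\,U(\theta)^2=\int_0^\theta\cos^2(s\omega)\Big[\Big(\frac U{\cos s\omega}\Big)_\omega\Big]^2d\omega .\tag{3.2}$$
If the coefficient of $U(\theta)^2$ is increased, the left side becomes equivalent to $\|U\|^2_{H^1(0,\theta)}$. Write
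$$Q_z(U)=\int_0^\theta\big(U_\omega^2-\tfrac14U^2\big)d\omega+zU(\theta)^2 .$$

*Radial multipliers.* Let $U=r^{1/2}u$, so that $r^{1/2}Pu=U_{tt}-U_{rr}-r^{-2}(U_{\omega\omega}+U/4)$. For $F=F(r)$, multiplication by $FU_r$ gives
$$\begin{aligned}
\int_KPu\,F\Big(u_r+\frac u{2r}\Big)={}&\frac d{dt}\iint FU_tU_r\,dr\,d\omega+\frac12\iint F'(U_t^2+U_r^2)\,dr\,d\omega\\
&+\int\Big(F-\frac{rF'}2\Big)\frac{Q_0(U)}{r^3}\,dr-\int_\Gamma Fu_n\Big(u_r+\frac u{2r}\Big).
\end{aligned}\tag{3.3}$$

Let $\mathsf T=\partial_t+v\partial_r$, $\tilde u=vu/(2r)$ and $\mathcal X_1u=\mathsf Tu+\tilde u$. On $\Gamma$ we have $u_n=Bu-b\mathsf Tu$, and
$$\mathsf Tu\,(\mathsf Tu+\tilde u)=(\mathsf Tu-\tilde u)^2+2\tilde u^2+\mathsf T\Big(\frac{3vu^2}{4r}\Big).$$
Adding the usual energy identity to (3.3) with $F=v$ therefore gives
$$\int_KPu\,\mathcal X_1u+\int_\Gamma Bu\,\mathcal X_1u=\frac{dE_1}{dt}+v\int\frac{Q_{a/2}(U)}{r^3}\,dr+b\int_\Gamma(\mathsf Tu-\tilde u)^2,\tag{3.4}$$
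where
$$E_1=\frac12\iint(U_t^2+2vU_tU_r+U_r^2)\,dr\,d\omega+\frac12\int\frac{Q_{3a/2}(U)}{r^2}\,dr .$$
By (3.2), $Q_{a/2}\ge0$ if $\lambda\ge\frac12$, and $Q_{a/2}$ is coercive if $\lambda>\frac12$. In both cases $E_1\approx\int_Ke(u)$.

*Constant multipliers.* For $\mathcal X_2=\partial_t-\mu\partial_1$,
$$\int_KPu\,\mathcal X_2u=\frac d{dt}\int_K\Big(\frac12|\partial u|^2-\mu u_tu_{y_1}\Big)+\int_\Gamma F_\mu ,$$
where
$$F_\mu=-(u_t-\mu\cos\theta\,u_r)u_n-\frac{\mu\sin\theta}2(u_t^2-u_r^2+u_n^2).$$
Substituting $u_n=-b\mathsf Tu$ in a quadratic boundary term costs $O(|Bu||\partial u|)$, which (3.1) allows. After this substitution,
$$F_\mu=(b-\mu A_0)u_t^2+(a-\mu B_0)u_tu_r+\mu C_0u_r^2,$$
with
$$A_0=\tfrac12(1+b^2)\sin\theta,\qquad B_0=b(\cos\theta+a\sin\theta),$$
$$C_0=\tfrac12(1-a^2)\sin\theta-a\cos\theta=\tfrac12(1+a^2)\sin\big((1-2\lambda)\theta\big).$$

We first obtain (3.1) with only the boundary part of $D$.

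*Case $\lambda>\frac12$.* The dissipation in (3.4) controls $\int_\Gamma\big((\mathsf Tu)^2+u^2/r^2\big)$. When $\mathsf Tu=0$, the boundary form of the multiplier $-\partial_1$ equals $\frac12\sin\theta\,(1-v^2)u_r^2$, which is positive. So for small $\mu>0$, the dissipation of $\mathcal X_1-\mu\partial_1$ controls $\int_\Gamma e(u)$.

*Case $\lambda<\frac12$.* Now $C_0>0$. Put $S=B_0^2+4A_0C_0$ and $S'=aB_0+2bC_0>0$. Expanding gives
$$S=b^2+2C_0\sin\theta,\qquad S'^2-a^2S=2C_0(b^2-a^2)\sin\theta>0 .$$
Choose $\mu=a/\sqrt S<v<1$. Then
$$4\mu C_0(b-\mu A_0)-(a-\mu B_0)^2=2a\big(S'/\sqrt S-a\big)>0,$$
so $F_\mu$ is positive definite. Since $u$ vanishes at the tip, Hardy's inequality on $\Gamma$ gives control of $\int_\Gamma e(u)$.

Add to the energy a small multiple of $\int_\Gamma u^2/r$. Its time derivative is $O(\int_\Gamma e(u))$ and is absorbed. The Poincaré and trace inequalities in $\omega$ then give $E\approx\int_Ke(u)$.

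*Case $\lambda=\frac12$.* Here $C_0=0$ and $B_0=b$. With $\mu=v$,
$$F_v=\frac{b^2-a^2}{b(1+a^2)}\,u_t^2 .$$
So the dissipation of $\mathcal X_1+\mathcal X_2$ controls $\int_\Gamma(u_t^2+rV_r^2)$, where $V=r^{-1/2}u$. Hardy's inequality
$$\int_0^Rr^{\eta-1}V^2\,dr\le4\eta^{-2}\int_0^Rr^{\eta+1}V_r^2\,dr$$
then gives control of $\int_\Gamma\hat r^\eta e(u)$.

*The interior part of $D$.* In each case, add a small multiple of (3.3) with $F=\hat r^\eta$. We have $rF'=\eta F/(1+r)$, and $Q_1$ is coercive. Hence the terms of (3.3) other than the time derivative are at least
$$c\int_K\frac{\hat r^\eta e(u)}{r(1+r)}-C\int_\Gamma\hat r^\eta e(u).$$
The last integral is absorbed by the boundary dissipation. ∎

**Perturbed operators.** Let
$$\tilde Pu=Pu+\partial_i\big[\tilde H_{p_i}(t,y,\partial u)\big].$$
Assume that $\tilde H_{p_2}=0$ when $y_2=p_2=0$. Assume also that at $p=\partial u$, for some function $h(t,y)$,
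$$|\tilde H|+|p||\tilde H_p|+\hat r\,|\partial_{t,y}\tilde H|\lesssim h\,|p|^2 .$$
The chain rule gives
$$\begin{aligned}
\partial_i[\tilde H_{p_i}]\,\mathcal Xu={}&\partial_i\big[\tilde H_{p_i}\mathcal Xu-X^i\tilde H\big]-\tilde H_{p_i}\big((\partial_iX^j)\partial_ju+\partial_i(Yu)\big)\\
&+(\operatorname{div}X)\tilde H+X\cdot\partial_{t,y}\tilde H .
\end{aligned}$$
The flux through the wall vanishes. So there is $\tilde E=E+O(\int_Kh\,e(u))$ with
$$\frac{d\tilde E}{dt}+cD(u)\le\int_K\tilde Pu\,\mathcal Xu+C\int_\Gamma\big(|Bu|\,e(u)^{1/2}+h\,e(u)\big)+C\int_K\frac h{\hat r}\,e(u).\tag{3.5}$$
If $\lambda<\frac12$ and $\tilde H$ depends only on $p$, the last integrand gains a factor $\hat r^\eta$.

All fluxes involve only $u$ and $\partial u$. Therefore (3.5) holds, by exhaustion of the domain, at the regularity of an attached flow.

**Lemma 2.** Let $w$ and $\bar w$ be defined for $t\le T$, and vanish at the tip, for $t\le0$, and for $r\ge R$. Put
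$$F=\mathcal P(w)-\mathcal P(\bar w),\qquad F_\Gamma=\mathcal B(w)-\mathcal B(\bar w).$$
If $\lambda=\frac12$, assume $F_\Gamma=0$. Suppose that for some $\ell_0\in[0,\frac12]$,
$$h:=|\partial w|+|\partial\bar w|+\hat r|\partial^2\bar w|\le\varepsilon\max(\hat r,\ell_0)^\eta .$$
If $\varepsilon\le\varepsilon(\eta,R,T)$, then $u=w-\bar w$ satisfies
$$\sup_{t\le T}\int_Ke(u)+\int_0^TD(u)\,dt\lesssim\int_0^T\!\!\int_K\hat r^{1-\eta}F^2+\int_0^T\!\!\int_\Gamma F_\Gamma^2+\ell_0 .\tag{3.6}$$
If $F_\Gamma=0$, then also
$$\sup_{t\le T}\int_Ke(u)\le C_*\|F\|_{L^1_tL^2_y}^2+C\ell_0,\tag{3.7}$$
with $C_*$ independent of $\eta,R,T$. If $\lambda<\frac12$ and $\bar w=0$, the hypothesis $h\le\varepsilon$ suffices, and the conclusions hold with $\ell_0=0$.

*Proof.* Apply (3.5) with
$$\tilde H=H(\partial\bar w+p)-H(\partial\bar w)-H_p(\partial\bar w)\cdot p,$$
and note that $|Bu|\le|F_\Gamma|+Ch|\partial u|$.

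On $\{\hat r\ge\ell_0\}$, the terms containing $h$ are at most $C\varepsilon(D+E)$. On $\{\hat r<\ell_0\}$ they are $O(\ell_0)$, because $e(u)$ is bounded. Cauchy–Schwarz and Gronwall's inequality give (3.6) and (3.7). For (3.7), the Gronwall factor is $e^{C\varepsilon T}\le2$.

The last assertion follows from the extra factor $\hat r^\eta$ noted after (3.5). ∎

Fix $c_*\in(1,1/M)$.

**Lemma 3 (finite speed).** Suppose the truncated cone $\{|y-y_0|\le c_*(t_0-t),\ t\ge t_2\}$ does not meet $r=0$. Let $w$ and $\bar w$ solve (2.1) in this cone with the same $f$. Assume that their gradients are small and that $\partial^2\bar w$ is bounded. If their Cauchy data agree on the base, then $w=\bar w$ in the cone. The same holds for the linear problem, without smallness.

*Proof.* Use the multiplier $X=\mathsf T-\mu\partial_1$ with $\mu>0$ small. It is timelike, smooth in the cone and tangent to the wall.

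When $Bu=0$, its flux on $\Gamma$ is $b(\mathsf Tu)^2$ plus $\mu$ times a form that is positive on $\mathsf Tu=0$. So this flux is positive definite. The flux through the side of the cone is also positive definite, because that side is spacelike.

With $\tilde H$ as in Lemma 2, the nonlinear terms are small perturbations of these fluxes. The interior terms are $O(|\partial u|^2)$, and Gronwall's inequality finishes the proof. ∎

In particular, a solution with small gradient and source (2.2), vanishing for $t\le0$, vanishes for $r\ge R_0+c_*t$.

## 4. Linear theory

Define
$$\|u\|_{V^k_s}=\sum_{j\le k}\|\hat r^{\,j-s-1}\nabla^ju\|_{L^2(K)},\qquad \|u\|_{Z^m_s}=\sum_{j+k\le m}\|e^{-t}\partial_t^ju\|_{L^2(\mathbb R;V_s^k)} .$$
These are equivalent to the Sobolev norms of $\hat r^{-s}u$ and $e^{-t}\hat r^{-s}u$ in the metrics $\hat r^{-2}dy^2$ and $dt^2+\hat r^{-2}dy^2$. Both metrics have bounded geometry. The usual Sobolev theory therefore gives, for $m\ge2$:

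* The pointwise bound $|u|\lesssim e^t\hat r^s\|u\|_{Z_s^2}$.
* After a cutoff to $t\le T+2$, multiplication maps $Z^m_s\times Z^m_{s'}$ into $Z^m_{s+s'}$.
* After the same cutoff, composition with a smooth function vanishing at $0$ is a smooth map on $Z^m_s$ for $s\ge0$.

Boundary data are regarded as restrictions of functions on $K$, with the quotient norm.

### 4.1 The elliptic problem

**Lemma 4.** Let $0<\sigma<\lambda$. For every $k\ge0$, the map
$$u\mapsto\big((1-\Delta)u,\ (u_n+au_r+bu)|_\Gamma\big)$$
is an isomorphism from $V_\sigma^{k+2}$, with the wall condition, onto $V^k_{\sigma-2}\times V^{k+1}_{\sigma-1}|_\Gamma$. The same holds for the adjoint condition $u_n-au_r+bu$, with $-\sigma$ in place of $\sigma$. Both statements remain true if the term $bu$ is omitted.

*Proof.* Consider the form
$$\mathfrak a(u,z)=\int_K(\nabla u\cdot\nabla z+uz)+\int_\Gamma(au_r+bu)z .$$
It is bounded on $V^1_\sigma\times V^1_{-\sigma}$, the term $u_rz$ being an $H^{-1/2}$–$H^{1/2}$ pairing. For $U\in V^1_0$ and $s=\sigma/(1+r)$,
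$$\mathfrak a(\hat r^\sigma U,\hat r^{-\sigma}U)=\int_K(U_r^2+U^2)+b\int_\Gamma U^2+\int_0^\infty\Big[\int_0^\theta(U_\omega^2-s^2U^2)\,d\omega+asU(\theta)^2\Big]\frac{dr}r .$$

Since $a>\tan s\theta$, (3.2) shows that the bracket is coercive, uniformly for bounded $r$. For large $r$, its negative part is absorbed by $\int_KU^2$. So the form is coercive on $V_0^1$.

Lax–Milgram gives unique weak solutions of the direct and adjoint problems. Summing the standard local estimates for oblique derivative problems over cells of size $\hat r$ gives the higher regularity. ∎

**Lemma 5 (the dual solution).** If $\lambda<1$, there is $z\not\equiv0$ with
$$\Delta z=z\ \text{ in }K,\qquad z_n-az_r+bz=0\ \text{ on }\Gamma,\qquad z_\omega=0\ \text{ on the wall}.$$
It satisfies $|z|+\hat r|\nabla z|\lesssim\hat r^{-\lambda}$, and $z\sim r^{-\lambda}\cos\lambda\omega$ at the tip. The same holds with the term $bz$ omitted.

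*Proof.* The function $r^{-\lambda}\cos\lambda\omega$ is harmonic and satisfies $z_n-az_r=0$ on $\Gamma$. Cut it off at $r\approx1$. The errors in the equation and in the boundary condition are $O(r^{-\lambda})$, with corresponding bounds on derivatives. As $\lambda<1$, Lemma 4 removes them by a correction lying in $V^k_{-\lambda/2}$ for all $k$. ∎

Set $Z=e^{-t}z$, so that $PZ=0$. With $f_1$ as in (2.3), define
$$\Lambda(\varphi_0,\varphi_1)=\iint Zf_1 .\tag{4.1}$$
By Green's formula, this is an integral of the Cauchy data over $\{t_*=0\}$. For $\varphi_0=0$ it is a nonzero constant times $\int e^{-My_1}z\,\varphi_1\,dy$. Since $z$ is real analytic and nonzero, $\Lambda$ is nontrivial on every disc.

### 4.2 The hyperbolic problem for $\lambda>\frac12$

Fix $\sigma\in(\frac12,\lambda)$ and $\eta\in(0,1)$ with $|\sigma-1|\le(1-\eta)/2$. Define
$$\|u\|_{\mathcal E}^2=\int_{\mathbb R}e^{-2t}\Big[\int_K\hat r^{\eta-1}\big(|\partial u|^2+u^2/\hat r^2\big)+\int_\Gamma e(u)\Big]dt,$$
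$$\|u\|_{\mathcal W^m}=\|u\|_{Z^m_\sigma}+\|\partial u\|_{Z^m_{\sigma-1}}+\|\partial^2u\|_{Z^m_{\sigma-2}}+\sum_{j\le m+1}\|\partial_t^ju\|_{\mathcal E}.$$

**Recovering spatial derivatives.** If $u\in\mathcal W^m$ and $\tilde g$ is any extension of $Bu$ to $K$, then
$$\|u\|_{\mathcal W^m}\lesssim\|Pu\|_{Z^m_{\sigma-2}}+\|\tilde g\|_{Z^m_{\sigma-1}}+\|\nabla\tilde g\|_{Z^m_{\sigma-2}}+\sum_{j\le m+1}\|\partial_t^ju\|_{\mathcal E}.\tag{4.2}$$

To prove this, write
$$(1-\Delta)u=Pu-u_{tt}+u,\qquad u_n+au_r+bu=\tilde g-bu_t+bu .$$
For $j+k\le m$, Lemma 4 bounds $\partial_t^ju$ in $V^{k+2}_\sigma$ by the data together with the norms of
$$\partial_t^{j+2}u\ \text{ in }V^k_{\sigma-2},\qquad \partial_t^{j+1}u\ \text{ and }\ \partial_t^ju\ \text{ in }V^{k+1}_{\sigma-1}.$$
Those norms with spatial order at most $1$ are controlled by the $\mathcal E$ terms, because $\sigma\le(3-\eta)/2$. The others are controlled by induction on $k$. This proves (4.2).

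**Band-limited functions.** For $\Xi\ge1$ let
$$\Pi=e^t\,\mathbf 1_{\{|D_t|\le\Xi\}}\,e^{-t}.$$
This is an orthogonal projection in $L^2(e^{-2t}dt)$. It commutes with $P$, $B$ and $\mathcal X$. On its range, $\partial_t$ is bounded, and the $\mathcal W^m$ norm is equivalent to $\|e^{-t}u\|_{L^2V_\sigma^{m+2}}$, with constants depending on $\Xi$.

Let $u=\Pi u$, let $\tilde P$ be as in (3.5) with $h\le\varepsilon\hat r^\eta$, and let $\mathbf k$ be a vector field with $|\mathbf k|\le\varepsilon$. For small $\varepsilon$ we have, uniformly in $\Xi$,
$$\|u\|_{\mathcal E}\lesssim\|\Pi\tilde Pu\|_{Z^0_{\sigma-2}}+\|e^{-t}\Pi(Bu+\mathbf k\cdot\partial u)\|_{L^2(\mathbb R\times\Gamma)} .\tag{4.3}$$

To see this, integrate (3.5) against $e^{-2t}$.

* The left side controls $\|u\|_{\mathcal E}^2$, since $\|e^{-t}u\|_{L^2_t}\le\|e^{-t}u_t\|_{L^2_t}$.
* On the right, $\mathcal Xu=\Pi\mathcal Xu$, so $\tilde Pu$ may be replaced by $\Pi\tilde Pu$. Cauchy–Schwarz then applies because $\sigma\ge(1+\eta)/2$.
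* On $\Gamma$, write $Bu=\Pi(Bu+\mathbf k\cdot\partial u)-\Pi(\mathbf k\cdot\partial u)$.

The remaining terms are $O(\varepsilon)\|u\|^2_{\mathcal E}$ and are absorbed.

**Lemma 6.**

1. $(P,B)$ is an isomorphism from $\Pi\mathcal W^m$ onto $\Pi L^2\big(e^{-2t}dt;\,V^m_{\sigma-2}\times V^{m+1}_{\sigma-1}|_\Gamma\big)$.
2. For data in $\bigcap_m(Z^m_{\sigma-2}\times Z^m_{\sigma-1})$, there is a solution in $\bigcap_m\mathcal W^m$, with corresponding bounds. It vanishes for $t\le0$ if the data do.

*Proof.* For $\operatorname{Re}\tau=1$, let
$$A(\tau)u=\big((\tau^2-\Delta)u,\ u_n+au_r+b\tau u\big).$$
Apply (3.1) to the real and imaginary parts of $e^{\tau t}u(y)$ and add. Then use Lemma 4 as in the proof of (4.2). This gives
$$\|u\|_{V_\sigma^{m+2}}\le C(\tau)\|A(\tau)u\|,$$
with $C(\tau)$ locally bounded. The operator $A(1)$ is invertible by Lemma 4, so every $A(\tau)$ is invertible by the method of continuity. Plancherel's theorem gives part 1.

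For part 2, project the data by $\Pi$ and solve. Estimates (4.3), applied to time derivatives, and (4.2) are uniform in $\Xi$, so we may let $\Xi\to\infty$.

If the data vanish for $t\le0$, then $E'\le0$ there. Since $e^{-2t}E$ is integrable, $E=0$ for $t\le0$. ∎

## 5. Proof of Theorem A

Take $\sigma=1+\alpha$, $\eta=\alpha$ and $\mathcal W=\mathcal W^4$. The requirement $\sigma<\lambda$ is where we use that the shock is weak.

We first solve (2.1) for $t\le T'$, where $T'$ is arbitrary. Let $\chi(t)$ be smooth, equal to $1$ for $t\le T'$ and to $0$ for $t\ge T'+1$. For $t\le T'+2$,
$$|\partial w|+\hat r|\partial^2w|\lesssim\hat r^\alpha\|w\|_{\mathcal W}.\tag{5.1}$$

On a small ball $\|w\|_{\mathcal W}<\varepsilon_1$ in $\Pi\mathcal W$, define
$$\mathcal F(w)=\Big(Pw+\Pi\,\partial_i\big[\chi H_{p_i}(\partial w)\big],\ \ Bw+\Pi\big[\chi g(\partial w)\big]\Big).$$
This is a smooth map into the target space of Lemma 6(1). The radius $\varepsilon_1$ will not depend on $\Xi$.

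**Step 1: $\mathcal F'(w)$ is invertible.** We have $\mathcal F'(w)u=\Pi(\tilde Pu,\ Bu+\mathbf k\cdot\partial u)$, with
$$\tilde H=\tfrac12\chi H_{pp}(\partial w)[p,p],\qquad \mathbf k=\chi g'(\partial w).$$
Since $H$ is even in $p_2$, the wall condition on $\tilde H$ holds. By (5.1), estimate (4.3) applies.

Combine (4.3) with the boundedness of $\partial_t$ on the range of $\Pi$, and with (4.2). In (4.2) the variable coefficients contribute $O(\varepsilon_1)\|u\|_{\mathcal W}$, uniformly in $\Xi$, and are absorbed. Hence
$$\|u\|_{\mathcal W}\le C_\Xi\|\mathcal F'(w)u\| .$$
The same bound holds along the segment of operators from $(P,B)$ to $\mathcal F'(w)$. By Lemma 6 and the method of continuity, $\mathcal F'(w)$ is invertible, with inverse bounded by $C_\Xi$.

**Step 2: a bound independent of $\Xi$.** Suppose $\mathcal F(w)=(s\Pi f,0)$ with $0\le s\le1$. We claim that
$$\|w\|_{\mathcal W}\le C\big(\|f\|_{Z^5_{\sigma-2}}+\|w\|_{\mathcal W}^2\big),\tag{5.2}$$
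with $C$ independent of $\Xi$.

By the product rules of §4, the nonlinear terms are $O(\|w\|^2_{\mathcal W})$ in the data norms of (4.2). By (4.3) for the constant coefficient problem, the same bound handles $\|\partial_t^jw\|_{\mathcal E}$ for $j\le4$.

For $j=5$, differentiate the equation:
$$\mathcal F'(w)\,\partial_t^5w=(s\Pi\partial_t^5f,0)+\Pi(\mathcal R,\mathcal R_\Gamma).$$
Each term of $\mathcal R$ is a bounded coefficient times at least two factors of the form $\partial_t^i\partial w$ or $\partial_t^i\partial^2w$. At most one factor is of the second form. The indices $i$ are at most $4$, and their sum is at most $5$.

So all factors but one have $i\le2$. These are bounded pointwise by $C\hat r^\alpha\|w\|_{\mathcal W}$ or $C\hat r^{\alpha-1}\|w\|_{\mathcal W}$, respectively. Estimating the remaining factor in its weighted $L^2$ norm gives
$$\|\mathcal R\|_{Z^0_{\sigma-2}}\lesssim\|w\|^2_{\mathcal W}.$$

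The terms of $\mathcal R_\Gamma$ contain only factors $\partial_t^i\partial w$. They are estimated in the same way, using the boundary part of the $\mathcal E$ norm. Now (4.3) and (4.2) give (5.2).

**Step 3: existence.** Solve the ordinary differential equation
$$\frac{dw}{ds}=\mathcal F'(w)^{-1}(\Pi f,0),\qquad w(0)=0 .$$
Along it, $\mathcal F(w(s))=(s\Pi f,0)$. For small $f$, (5.2) and continuity keep $\|w\|_{\mathcal W}\le2C\|f\|_{Z^5_{\sigma-2}}<\varepsilon_1/2$. The speed is bounded by Step 1, so the solution reaches $s=1$.

Let $\Xi\to\infty$. A subsequence converges weakly in $\mathcal W$, and locally in $C^2$ away from the tip. Since $\Pi\to I$ strongly, the limit solves (2.1) for $t\le T'$, and $\|w\|_{\mathcal W}\lesssim\delta$.

For $t\le0$, (3.5) gives $\tilde E'\le\tilde E$. Since $e^{-2t}\tilde E$ is integrable, $w=0$ there.

**Step 4: the initial data and uniqueness.** Since $c_*M<1$, the backward cone from a point with $t>0$ and $t_*<0$, truncated at $t=0$, avoids the tip and stays in $\{t_*<0\}$. By Lemma 3, $w=\zeta w^0$ for $t_*\le0$. So $w$ has the prescribed initial data.

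The set $\{t_*\le T,\ 0\le t,\ r\le R_0+c_*t\}$ is bounded. For $T'$ large, extension by zero therefore defines $w$ on all of $\{t_*\le T\}$. Inverting the hodograph map and using (5.1) gives the required attached flow.

A second flow with $|\partial\varphi|\le\varepsilon_0\hat r^\alpha$ agrees with this one for $t\le c_+M_*T$, by Lemma 2 with $\ell_0=0$. It agrees on the rest of $\{t_*\le T\}$ by Lemma 3. ∎

## 6. Proofs of Theorems B and C

By §2, Theorem B follows from the next proposition with $f'=0$. Note that $\{t\le T\}\subset\{t_*\le T/(c_+M_*)\}$. The extra source $f'$ is needed for Theorem C.

**Proposition 7.** Let $\lambda<1$, and let $f_\delta$ be as in (2.3) with $\Lambda=\iint Zf_1\ne0$. There is $T$ such that, for each $\alpha\in(0,\frac12)$, there are $\varepsilon_0,\delta_0,N$ with the following property.

Let $0<\delta\le\delta_0$ and $f=f_\delta+f'$, where $|f'|\le\delta^N$ and $f'$ is supported in $\{0\le t\le R_0,\ r\le R_0\}$. Then no solution of (2.1) on $\{t\le T\}$ that vanishes for $t\le0$ satisfies
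$$|\partial w|\le\varepsilon_0(\hat r+\delta)^\alpha.\tag{6.1}$$
If $\lambda<\frac12$, one may take $\alpha=0$.

*Proof.* Suppose $w$ is such a solution, with $T>R_0$ to be chosen. It vanishes for $r\ge R:=R_0+c_*T$.

**Parameters.** If $\lambda<\frac12$, it is enough to treat $\alpha=0$. Take $N=3$ and $0<\eta<1-2\lambda$.

If $\lambda\ge\frac12$, choose $\kappa>0$ with
$$3\kappa+\frac{2\kappa}{1-\lambda}<\alpha,\tag{6.2}$$
and put $\mu=1-\lambda+\kappa$. If $\lambda>\frac12$, take $\kappa$ so small that also $\mu<\frac12$. Choose $N\ge\max(3,1/\mu)$ and $\eta=\kappa/(2N)$. Then (6.1) implies $|\partial w|\le2\varepsilon_0\max(\hat r,\delta^N)^\eta$, so Lemma 2 applies with $\ell_0=\delta^N$.

For dyadic $s\le R$, define
$$A(s)=s^{-2}\int_0^T\!\!\int_{K\cap\{s<r<2s\}}|\partial w|^2+s^{-1}\int_0^T\!\!\int_{\Gamma\cap\{s<r<2s\}}|\partial w|^2 .$$
Take $\varepsilon_0$ small and then $\delta$ small. Hypothesis (6.1) and Lemma 2 with $\bar w=0$ give
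$$\sup_{t\le T}\int_Ke(w)\le C_1\delta^2,\qquad A(s)\lesssim\min\big((s+\delta)^{2\alpha},\ \delta^2s^{-1-\eta}\big).\tag{6.3}$$
By (3.7), $C_1$ is independent of $T$ and $\alpha$.

**Step 1: attachment forces large quadratic terms.** Green's formula and the adjoint boundary condition for $z$ give
$$\int_0^T\!\!\int_KZ\,Pw+\int_0^T\!\!\int_\Gamma Z\,Bw=\Big[\int_KZ(w_t+w)+b\int_\Gamma Zw\Big]_{t=T}.$$
To justify this, excise the region $r<s$. Attachment gives $|w|\lesssim r$, so the terms on the arc $r=s$ and at its endpoint are $O(s^{1-\lambda})$. They vanish as $s\to0$ because the shock is strong.

Substitute $Pw=f-\partial_i[H_{p_i}(\partial w)]$ and $Bw=-g(\partial w)$. Before removing the excision, integrate the divergence term by parts. Since $H_p$ and $g$ are $O(|\partial w|^2)$, Lemma 5 gives
$$\Big|\iint Zf\Big|\le C_2R^2e^{-T}\delta+C\sum_ss^{1-\lambda}A(s).$$

The first term on the right bounds all contributions at $t=T$. It comes from (6.3), Cauchy–Schwarz and the trace inequality $\int_\Gamma w^2/r\lesssim\int_Ke(w)$. The constant $C_2$ is independent of $T$ and $\alpha$.

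The left side is $|\Lambda|\delta+O(\delta^2)$. Fix $T$ so that $C_2R^2e^{-T}\le|\Lambda|/2$. Then for small $\delta$,
$$\delta\lesssim\sum_ss^{1-\lambda}A(s).\tag{6.4}$$
We show that the right side is $o(\delta)$.

**Step 2: the case $\lambda<\frac12$.** Split the sum at $s=\delta^{2/(1+\eta)}$ and use (6.3). The sum is $O(\delta^{2(1-\lambda)/(1+\eta)})$. This is $o(\delta)$ because $\eta<1-2\lambda$, which contradicts (6.4).

**Step 3: an improved bound for $\lambda\ge\frac12$.** We claim that
$$A(s)\lesssim\delta^{2-3\kappa}s^{-2\mu}.\tag{6.5}$$
For $\lambda=\frac12$, this follows from (6.3). For $\lambda>\frac12$, we compare $w$ with an approximate solution.

Let $k_0\ge1$ be the largest integer with $k_0\mu<\frac12$. Define $w_1,\dots,w_{k_0}$, all vanishing for $t\le0$, as follows. First,
$$Pw_1=f_\delta/\delta,\qquad Bw_1=0 .$$
For $k\ge2$, let $-(Pw_k,Bw_k)$ be the coefficient of $\xi^k$ in the Taylor expansion of the nonlinear part of $(\mathcal P,\mathcal B)\big(\sum_{i<k}\xi^iw_i\big)$. We cut this coefficient off for $t>T$.

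Apply Lemma 6(2) successively with $\sigma=1-k\mu\in(\frac12,\lambda)$, each time with an admissible value of $\eta$ in §4.2. By the product rule, the data for $w_k$ lie in $Z^m_{-1-k\mu}\times Z^m_{-k\mu}$ for all $m$. So for $t\le T$, uniformly in $\delta$,
$$|w_k|/r+|\partial w_k|+r|\partial^2w_k|\lesssim r^{-k\mu}.$$
By Lemma 3, $w_k=0$ for $r\ge R_0+c_*t$.

Let $\ell=\delta^{(1-\kappa)/\mu}$, so that $\ell\ge\delta^N$. Let $\chi_0$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$\bar w=\chi_0(r/\ell)\sum_{k\le k_0}\delta^kw_k .$$
For $r\ge\ell$ we have $\delta r^{-\mu}=\delta^\kappa(\ell/r)^\mu$. Hence
$$|\partial\bar w|+r|\partial^2\bar w|\lesssim\delta r^{-\mu}\,\mathbf 1_{\{r\ge\ell\}}\le\delta^\kappa=\delta^{\kappa/2}\ell_0^\eta ,$$
and Lemma 2 applies to the pair $w,\bar w$.

The residual satisfies
$$r\,|\mathcal P(\bar w)-f_\delta|+|\mathcal B(\bar w)|\lesssim(\ell/r)^{1/2}\,\mathbf 1_{\{r\ge\ell\}} .$$
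For $\ell\le r\le2\ell$, this follows from the preceding bound. For $r\ge2\ell$, Taylor's formula bounds the left side by $C(\delta r^{-\mu})^{k_0+1}$, and $(k_0+1)\mu\ge\frac12$.

Now (3.6) gives $\int_0^TD(w-\bar w)\,dt\lesssim\ell^{1-\eta}$. Since $2\mu<1$, for $s\ge\ell$ we obtain
$$A(s)\lesssim\delta^2s^{-2\mu}+\ell^{1-\eta}s^{-1-\eta}\lesssim\ell^{-2\eta}(\ell/s)^{2\mu}\le\delta^{2-3\kappa}s^{-2\mu}.$$
For $s<\ell$, the right side of (6.5) exceeds $1$. This proves (6.5).

**Step 4: conclusion for $\lambda\ge\frac12$.** Let $s_0=\delta^{(1-\alpha)/(1-\lambda)}$. Since $\alpha<\lambda$, we have $s_0\le\delta$. Use $A(s)\lesssim\delta^{2\alpha}$ for $s\le s_0$, and (6.5) for $s>s_0$:
$$\sum_ss^{1-\lambda}A(s)\lesssim\delta^{2\alpha}s_0^{1-\lambda}+\delta^{2-3\kappa}s_0^{-(1-\lambda)-2\kappa}\lesssim\delta^{\,1+\alpha-3\kappa-2\kappa/(1-\lambda)} .$$
By (6.2) this is $o(\delta)$, which contradicts (6.4). ∎

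**Proof of Theorem C.** Choose $\phi\in C_c^\infty(\Omega_0)$ with $\Lambda(0,\phi)\ne0$, and let $T$ be given by Proposition 7. For large $L$ and $j_0$, take
$$\varphi_0=0,\qquad \varphi_1(x)=\sum_{j\ge j_0}\delta_j\,\phi(L^jx),\qquad \delta_j=e^{-j!}.$$
These data are smooth and vanish to infinite order on $\partial\Omega_0$. They tend to $0$ in every $C^k$ as $j_0\to\infty$.

Suppose an attached flow exists near $(0,0)$ with $\partial\varphi\in C^{0,\alpha}$. We may assume $\alpha<\frac12$. Since $\partial\varphi(0,0)=0$, the reduction of §2 applies in a smaller neighbourhood.

At the tip, $w_t=w_{y_2}=0$. The shock condition there reads
$$(a\cos\theta-\sin\theta)\,w_{y_1}+O(w_{y_1}^2)=0 .$$
As $\lambda\ne1$, it follows that $\partial w(t,0)=0$. Thus $|\partial w|\le Cr^\alpha$.

Extend $w$ to $t_*<0$ by applying the rescaled construction of §2 to each bump. For large $L$ the pieces have disjoint supports, and the bound $|\partial w|\le Cr^\alpha$ persists. The function $w^{(j)}=L^jw(L^{-j}\,\cdot)$ solves (2.1) with source
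$$\sum_iL^{i-j}f_{\delta_i}(L^{i-j}\,\cdot).$$

For large $L$, the terms with $i<j$ vanish on $\{t\le T\}$. The terms with $i>j$ sum to $O(\delta_{j+1})$, which is at most $\delta_j^N$ for large $j$.

By Lemma 3, $w^{(j)}$ vanishes for $R\le r\le R+1$ and $t\le T$. We redefine it to be zero for $r\ge R$. Then
$$|\partial w^{(j)}|\le CL^{-j\alpha}\hat r^\alpha .$$
For large $j$ this contradicts Proposition 7. ∎

## 7. Proof of Theorem D

Suppose a steady attached flow has $|\nabla\varphi|\le\varepsilon$, and first suppose that the face is flat. The reduction of §2 gives a Lipschitz function $w(y,y')$ on $K\times\mathbb R^{d-2}$ with
$$\Delta w+a^{ij}(\nabla w)\partial_{ij}w=0,\qquad w_n+aw_r+g(\nabla w)=0\ \text{ on }\Gamma,\qquad w_{y_2}=0\ \text{ on the wall}.$$
Here $a^{ij}(0)=0$ and $g=O(|p|^2)$. Local $W^{2,p}$ and Schauder estimates, rescaled to balls of radius comparable to $r$, give $r|\nabla^2w|\lesssim\varepsilon$.

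For fixed $\mathbf h\in\mathbb R^{d-2}$, the difference
$$u=w(y,y'+\mathbf h)-w(y,y')$$
is bounded and Lipschitz. It satisfies $u_{y_2}=0$ on the wall, together with linear equations
$$\begin{aligned}
\mathcal Lu&:=\Delta u+O(\varepsilon):\nabla^2u+O(\varepsilon/r)\cdot\nabla u=0,\\
\mathcal Nu&:=u_n+au_r+O(\varepsilon)\cdot\nabla u=0\quad\text{on }\Gamma .
\end{aligned}\tag{7.1}$$
We need two facts about such operators, both for small $\varepsilon$.

**(i) Comparison principle.** Let $0<\sigma<\lambda$ and
$$S_\sigma=r^\sigma\cos(\sigma'\omega+\omega_0).$$
Choose $\sigma'>\sigma$ close to $\sigma$ and $\omega_0>0$ small, so that $\sigma'\tan(\sigma'\theta+\omega_0)<a\sigma$. Then
$$\mathcal LS_\sigma\le-cr^{\sigma-2},\qquad \mathcal NS_\sigma\ge cr^{\sigma-1},\qquad -\partial_2S_\sigma\ge cr^{\sigma-1}\ \text{ on the wall}.$$

Let $u$ be a subsolution, meaning $\mathcal Lu\ge0$, $\mathcal Nu\le0$ and $-u_{y_2}\le0$ on the wall. Suppose that $u\le0$ on the edge, and that $u\le C(1+r)^{\sigma_0}$ for some $\sigma_0<\sigma$. Then $u\le0$.

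Indeed, for $0<\iota'\ll\iota$, a positive supremum of
$$u-\iota S_\sigma-\iota'\sqrt{1+|y'|^2}$$
would be attained at a point with $0<r\le R(\iota)$. The strict inequalities above exclude this. Now let $\iota'\to0$ and then $\iota\to0$.

**(ii) Growth away from the edge.** Fix $\lambda<\sigma_2<\sigma_1<1$ with $\sigma_2\tan(\sigma_2\theta)>a\sigma_1$. This is possible because the shock is strong. In the cylinder $\mathcal Q=\{r<r_0,\ |y'-y_0'|<1\}$, let
$$V=r^{\sigma_1}\cos\sigma_2\omega-2r_0^{\sigma_1}|y'-y'_0|^2 .$$
For small $r_0$ we have $\mathcal LV>0$, $\mathcal NV<0$, and $V_{y_2}=0$ on the wall.

Let $u$ solve (7.1) and the wall condition in $\mathcal Q$. Suppose that for some $c_1>0$,
$$u\ge0\ \text{ on the edge},\qquad u\ge c_1\ \text{ on }r=r_0,\qquad u\ge-c_1\ \text{ on }|y'-y_0'|=1 .$$
The maximum principle gives $u\ge c_1r_0^{-\sigma_1}V$, so $u(y,y_0')\gtrsim r^{\sigma_1}$. Since $\sigma_1<1$, *such a function cannot be Lipschitz and vanish at $(0,y_0')$.*

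**Proof of (a).** On the edge, $w=e_0$. Choose $\mathbf h$ so that $e_0$ and $e_0(\cdot+\mathbf h)$ have disjoint supports. The edge values of $u$ are then nonconstant, and attain their maximum $m_0$ at some $y_0'$.

By (i), $m_0-u\ge0$. By the strong maximum principle and Hopf's lemma, $m_0-u>0$ for $r>0$. But $m_0-u$ is Lipschitz and vanishes at $(0,y_0')$, which contradicts (ii).

**Proof of (b).** If the assertion fails for a given $\psi$, there is a sequence of solutions with $0<\delta\le\varepsilon\to0$.

Before making the hodograph transformation, flatten the face by a diffeomorphism $O(\delta)$-close to the identity. Choose it to be the identity near the shock and outside a fixed compact range of $r>0$. The bound $r|\nabla^2w|\lesssim\varepsilon$ still holds.

Since $\varphi=0$ solves the interior equation, the flattening adds only a term $O(\delta\varepsilon)$ to that equation. The slip condition becomes
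$$w_{y_2}=\delta\Big(\frac qk\,\psi'(M_*y_1)\chi(\delta y')\cos y_3+O(\varepsilon)\Big),$$
with the error bounded in $C^1$. Both extra terms are supported in a fixed compact range of $r>0$.

Let $u^\delta=\delta^{-1}\big(w(\cdot+\pi e_3)-w\big)$. This function is bounded and Lipschitz, and it vanishes on the edge. It satisfies
$$\mathcal Lu^\delta=O(\varepsilon),\qquad \mathcal Nu^\delta=0,\qquad \partial_2u^\delta=\psi_*(y_1)\chi(\delta y')\cos y_3+O(\varepsilon)\ \text{ on the wall},$$
where $\psi_*=-2(q/k)\psi'(M_*\,\cdot)$. The right sides are supported in the same range of $r$.

For each $\sigma\in(0,\lambda)$, comparison with $C_\sigma S_\sigma$ gives $|u^\delta|\le C_\sigma r^\sigma$ once $\varepsilon$ is small. By local elliptic estimates, a subsequence converges locally uniformly up to the edge, and locally in $C^1$ away from it.

By (i), the limiting constant coefficient problem has only one solution with these bounds. So the limit is $W(y)\cos y_3$, where $W$ is the solution, provided by Lemma 4 after lifting the wall data, of
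$$\Delta W=W,\qquad W_n+aW_r=0\ \text{ on }\Gamma,\qquad W_{y_2}=\psi_*\ \text{ on the wall}.$$

The exponents of the homogeneous corner problem are $0$ and $\lambda+j\pi/\theta$ for $j\in\mathbb Z$ [9, Lemma 8.1]. The only one in $(0,1)$ is $\lambda$, and it is simple. Kondrat'ev's expansion theorem [16] therefore gives
$$W=k_*r^\lambda\cos\lambda\omega+O(r^{\sigma_1})\qquad(r\to0),$$
with the corresponding expansion for $\nabla W$.

Let $z$ be the dual solution of Lemma 5 with the term $bz$ omitted. If $k_*=0$, Green's formula has no contribution from the tip, and it yields
$$\int_0^\infty\psi_*(y_1)\,z(y_1,0)\,dy_1=0 .$$
But $z(y_1,0)\sim y_1^{-\lambda}$ is not constant. So we can choose $\psi\in C_c^\infty(0,\infty)$ for which this integral is nonzero, and then $k_*\ne0$.

Replacing $u^\delta$ by $-u^\delta$ if necessary, assume $k_*>0$. Take $y_0'=0$. Choose $r_0$ so small that the sources vanish and $W>0$ for $0<r\le r_0$.

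On $\overline{\mathcal Q}$ we have $\cos y_3\ge\cos1$, and $u^\delta\to W\cos y_3$ uniformly. So for small $\delta$, $u^\delta$ satisfies the hypotheses of (ii). It is Lipschitz and vanishes on the edge, which is a contradiction. ∎
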